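\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}

\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\T}{\mathcal T}
\newcommand{\Tb}{\overline{\mathcal T}}
\newcommand{\M}{\mathcal M}
\newcommand{\LL}{\mathcal L}
\newcommand{\Mod}{\operatorname{Mod}}
\newcommand{\PMod}{\operatorname{PMod}}
\newcommand{\Alb}{\operatorname{Alb}}
\newcommand{\Pic}{\operatorname{Pic}}
\newcommand{\avg}{\operatorname{avg}}
\newcommand{\dv}{\operatorname{div}}

\title[The Shafarevich Conjecture and Mapping Class Groups]{The Shafarevich Conjecture for Subgroups of Mapping Class Groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that the universal cover of a compact K\"ahler manifold is holomorphically convex whenever its fundamental group embeds in a mapping class group. More generally, let $X$ be compact K\"ahler or smooth quasi-projective. Every homomorphism from $\pi_1(X)$ to a mapping class group factors, on a finite cover, through a holomorphic map to an aspherical manifold with Stein universal cover. No hypothesis is made on the image. This gives the analogue for mapping class groups of the linear Shafarevich theorem of Eyssidieux, Katzarkov, Pantev and Ramachandran.
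\end{abstract}

\maketitle

\section{Introduction}

Shafarevich asked whether the universal cover of a smooth complex projective variety is holomorphically convex. The main positive answers have come from linear representations of the fundamental group. Katzarkov \cite{Ka} treated nilpotent groups, Eyssidieux \cite{Ey} reductive linear groups, and Eyssidieux, Katzarkov, Pantev and Ramachandran \cite{EKPR} all complex linear groups. The theory has been extended to K\"ahler manifolds \cite{CCE} and to quasi-projective varieties \cite{BBT}; see Deng's survey \cite{Deng}. Counterexamples to the general conjecture were announced recently \cite{O1,O2}. The problem is now to decide for which fundamental groups it holds.

We consider subgroups of the mapping class group $\Mod(S)$ of a closed oriented surface $S$ with finitely many marked points. This includes surfaces with boundary, whose groups embed in those of closed surfaces. As far as we know, linearity of $\Mod(S)$ is open in genus at least three, so the results above do not apply. These groups act instead on the Weil--Petersson completion $\Tb$ of Teichm\"uller space $\T$. The space $\T$ is Stein, while $\Tb$ is not even locally compact. Harmonic maps into $\Tb$ therefore produce holomorphic functions only if they stay away from the boundary. Sun \cite{Sun} showed that they do, by trapping the map near convex sets on smaller and smaller scales. We use this idea to prove the following.

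\begin{theorem}\label{main}
Let $X$ be a compact K\"ahler manifold and let $\rho:\pi_1(X)\to\Mod(S)$ be any homomorphism. There is a normal subgroup $N$ of $\pi_1(X)$, contained in $\ker\rho$, such that $\widetilde X/N$ is holomorphically convex. If the image of $\rho$ is sufficiently large, one can take $N=\ker\rho$. The same holds if $X$ is smooth quasi-projective and $\rho$ is infinite at infinity.

In particular, if a finite index subgroup of the fundamental group of a compact K\"ahler manifold embeds in a mapping class group, then the universal cover is holomorphically convex.
\end{theorem}

The terms are defined in Section~\ref{concepts}. One cannot always take $N=\ker\rho$. If $X$ is a simple abelian surface and $\rho$ has infinite cyclic image, then $\widetilde X/\ker\rho$ is noncompact and has only constant holomorphic functions.

Theorem~\ref{main} is deduced from a factorization theorem.

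\begin{theorem}\label{factor}
Let $X$ be a compact K\"ahler manifold or a smooth quasi-projective variety, and let $\rho:\pi_1(X)\to\Mod(S)$ be any homomorphism. There are a finite \'etale cover $X'\to X$, a complex manifold $Y$ with contractible Stein universal cover, a holomorphic map $\Phi:X'\to Y$ and a homomorphism $\hat\rho:\pi_1(Y)\to\Mod(S)$ such that
\[
\rho|_{\pi_1(X')}=\hat\rho\circ\Phi_*.
\]
If $X$ is quasi-projective, then so is $Y$, and $\Phi$ is algebraic.
\end{theorem}

The closest earlier work is that of Daskalopoulos and Mese \cite{DM1,DM2}. For sufficiently large images they construct equivariant pluriharmonic maps to $\Tb$, and show that such a map is holomorphic or antiholomorphic if its rank is at least three. Theorem~\ref{factor} has no assumption on the rank and allows reducible images. In the reducible case, Dehn twists about the reducing curves form a central extension which is invisible to harmonic maps into $\Tb$.

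We record two consequences.

\begin{corollary}\label{mixed}
Let $X$ be smooth projective. If a finite index subgroup of $\pi_1(X)$ embeds in $\mathrm{GL}_r(\C)\times\Mod(S_1)\times\dots\times\Mod(S_k)$, then $\widetilde X$ is holomorphically convex. This applies whenever $\pi_1(X)$ embeds in a group built from a complex linear group by finitely many extensions whose kernels are closed orientable hyperbolic surface groups.
\end{corollary}

\begin{corollary}\label{morphism}
Let $X$ be smooth projective. Every $\rho:\pi_1(X)\to\Mod(S)$ has a Shafarevich morphism. That is, there is a holomorphic map with connected fibers from $X$ onto a normal compact complex space which contracts a connected closed subvariety $Z$ to a point if and only if $\rho(\pi_1(Z))$ is finite.
\end{corollary}

\subsection{Outline of this paper}
Section~2 collects the results we quote.

Section~3 shows that harmonic maps into $\Tb$ avoid the boundary. The statement and the induction over dyadic scales are due to Sun \cite{Sun}. We give a full proof, in which sublevel sets of a length function serve as the convex sets and a doubling estimate replaces the analysis of tangent maps. That estimate is proved in Appendix~I, by the frequency method used in \cite{GL,GS}.

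Section~4 treats sufficiently large images. The alternative proved there is modeled on the rank two theorem of Corlette and Simpson \cite{CS}. In Case~I there is a harmonic map of finite energy, and we follow Siu \cite{Siu}, Jost--Yau \cite{JY} and Carlson--Toledo \cite{CT}. In Case~II we find a fibration directly, by adapting an argument of Loray, Pereira and Touzet \cite{LPT} for $\mathrm{SL}_2$. The details are in Appendix~II.

Section~5 treats arbitrary homomorphisms and proves the results stated above. The twists are recorded by a bundle of algebraic tori, much as higher Albanese manifolds record nilpotent quotients in \cite{Ka,EKPR}.

\subsection{Main Concepts}\label{concepts}
All manifolds and varieties are connected.
\begin{itemize}
\item \emph{Holomorphic convexity.} We use only that a complex manifold with a proper holomorphic map to a Stein manifold is holomorphically convex, and that the property passes to closed submanifolds, products and finite quotients.
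\item \emph{Sufficiently large subgroups} (cf.\ \cite{MP}). These are the subgroups of $\Mod(S)$ containing two pseudo-Anosov classes with disjoint fixed sets in the space $\mathcal{PML}$ of projective measured laminations.
\item \emph{Meridians.} We write a smooth quasi-projective variety as $X=\overline X\setminus D$, with $\overline X$ smooth projective and $D$ a simple normal crossing divisor. A meridian is a small loop around a component of $D$.
\item \emph{Infinite at infinity.} We say this of $\rho$ if, for every holomorphic disc in $\overline X$ meeting $D$ exactly at its center, a loop around the center has image of infinite order.
\end{itemize}

\section{Preliminaries}

\subsection{Mapping Class Groups}\label{mcg}
We assume that the punctured surface has negative Euler characteristic. Let $\PMod(S)$ be the subgroup fixing each marked point. Let $\Mod(S)[3]\subset\PMod(S)$ be the subgroup acting trivially on the mod $3$ homology of the punctured surface. It has finite index and is torsion-free. Its elements are \emph{pure}: an element that preserves a multicurve preserves each curve with its two sides, and is the identity on each complementary piece on which it is periodic \cite{Iv}.

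If no finite index subgroup of $\Gamma\subset\Mod(S)$ preserves a multicurve, then $\Gamma$ is finite, virtually cyclic or sufficiently large. The stabilizer of a fixed point in $\mathcal{PML}$ of a pseudo-Anosov class is virtually cyclic \cite{Iv,MP}.

\begin{lemma}\label{normal}
Let $\Gamma$ be torsion-free and sufficiently large. Every $\Gamma$-orbit in $\mathcal{PML}$ is infinite, and a normal subgroup of $\Gamma$ fixing a point of $\mathcal{PML}$ is trivial.
\end{lemma}

\begin{proof}
By north--south dynamics, every orbit accumulates at the attracting points of two independent pseudo-Anosov elements. A normal subgroup with a fixed point fixes an orbit closure pointwise, so it fixes both attracting points. Their stabilizers have finite intersection.
\end{proof}

Teichm\"uller space is contractible and Stein, and $\M=\T/\Mod(S)[3]$ is a smooth quasi-projective variety. Holomorphic maps from smooth quasi-projective varieties to $\M$ are algebraic; see \cite{Im} for curves and \cite{JK} for the reduction to curves.

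\subsection{The Weil--Petersson Completion}
Let $\ell_\alpha:\Tb\to[0,\infty]$ be the length function of a simple closed curve $\alpha$. It is continuous, and the strata of $\Tb$ are indexed by the multicurves on which the lengths vanish. Put $\lambda_\alpha=\operatorname{grad}\ell_\alpha^{1/2}$. Let $L$ be the sum of the lengths of a fixed finite filling set of curves, and put $s=\min(1,\inf_\alpha\ell_\alpha^{1/2})$. We use the following facts, with constants depending only on $S$ and $L$.
\begin{itemize}
\item[(W1)] The space $\Tb$ is a complete CAT(0) space. A geodesic starting in $\T$ stays in $\T$, except possibly at its other endpoint \cite{DW,W2}.
\item[(W2)] Length functions are convex. The sets $K_c=\{L\le c\}$ are compact and convex, and they exhaust $\T$ \cite{W1}.
\item[(W3)] Where $\ell_\alpha\le1$, the norm $|\lambda_\alpha|$ is uniformly bounded and
\[
\nabla_U\lambda_\alpha=3\ell_\alpha^{-1/2}\langle J\lambda_\alpha,U\rangle J\lambda_\alpha+O(\ell_\alpha^{3/2}|U|)
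\]
with a uniform constant \cite{W3}, \cite[Section 3]{W4}. In particular $s$ is Lipschitz. It vanishes exactly on $\Tb\setminus\T$.
\item[(W4)] On $\T$ we have $|\operatorname{grad}\log L|\le C_1/s$. This combines the standard bound $|d\ell_\beta(\mu)|\le2\ell_\beta\|\mu\|_\infty$ with the bound $\|\mu\|_\infty\le Cs^{-1}\|\mu\|_{WP}$ for harmonic Beltrami differentials \cite[Section 3]{BW}.
\item[(W5)] The metric is K\"ahler and real analytic, with strongly negative curvature in the sense of Siu \cite{Sch}.
\end{itemize}

\subsection{Harmonic Maps into NPC Spaces}\label{npc}
Harmonic means locally energy minimizing. The Dirichlet problem for maps to $\Tb$ has a unique solution, with interior Lipschitz bounds depending only on the energy and the domain. If $u,v$ are harmonic and $K$ is closed and convex, then $d^2(u,v)$ and $d(u,K)$ are subharmonic \cite{GS,KS1}.

Let $X$ be a complete Riemannian manifold with finitely generated fundamental group, and let $\rho:\pi_1(X)\to\Mod(S)$ have sufficiently large image. If there is an equivariant map $\widetilde X\to\Tb$ of finite energy, then there is a harmonic one of finite energy. Indeed, the action is proper in the sense of Korevaar and Schoen by \cite{DW}, so \cite[Theorem 2.1.3, Remark 2.1.5]{KS2} applies.

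\subsection{Fibrations over Curves}
From now on $X$ is compact K\"ahler or smooth quasi-projective. In the second case, maps to curves are understood to be algebraic. We say that $\rho$ \emph{virtually factors through a curve} if there are a finite \'etale cover $X'$, a nonconstant holomorphic map $f:X'\to C$ to a hyperbolic curve, and a homomorphism $\rho_0$ with $\rho|_{\pi_1(X')}=\rho_0\circ f_*$.

\begin{theorem}[{Totaro \cite[Theorem 2.1]{To}}]\label{totaro}
Three pairwise disjoint connected effective divisors on a smooth projective variety, with proportional rational cohomology classes, are rational multiples of fibers of a morphism with connected fibers onto a smooth curve.
\end{theorem}

\begin{lemma}\label{descent}
Let $f:X\to C$ be a surjective map to a curve with connected general fiber $F$. Let $\rho$ have torsion-free nonabelian image and be trivial on $\pi_1(F)$. Then $C$ is hyperbolic and $\rho=\rho_0\circ f_*$ for some $\rho_0$.
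\end{lemma}

\begin{proof}
Over the complement $C^0$ of a finite set, $f$ is a fiber bundle $X^0\to C^0$. So $\rho|_{\pi_1(X^0)}$ factors through $\pi_1(C^0)$. A power of a small loop around a point of $C\setminus C^0$ lifts to a loop around a component of the fiber, which is trivial in $X$. The small loop thus has torsion image, hence trivial image. Since $\pi_1(X^0)\to\pi_1(X)$ is onto, $\rho$ factors through $\pi_1(C)$. This group is nonabelian, so $C$ is hyperbolic.
\end{proof}

If $X$ is quasi-projective of dimension at least two, let $\overline W\subset\overline X$ be a general complete intersection surface, and put $W=\overline W\cap X$. In dimension two this means $W=X$. The pair $(X,W)$ is $2$-connected \cite[Part II, 1.2]{GM}, and every meridian of $X$ is a meridian of $W$.

\begin{lemma}\label{extend}
If $\rho|_{\pi_1(W)}$ virtually factors through a curve, then so does $\rho$.
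\end{lemma}

\begin{proof}
Finite covers of $X$ and $W$ correspond, and the covering pairs are $2$-connected. So we may assume that $\rho=\rho_0\circ f_*$ with $f:W\to C$. After another cover, $C$ is complete or has at least two punctures. Its map to the semi-abelian Albanese variety $\Alb(C)$ is then a closed embedding. As $\Alb(W)=\Alb(X)$, the map $f$ extends to $g:X\to\Alb(C)$.

Let $\beta$ be an invariant $2$-form on $\Alb(C)$. The logarithmic form $g^*\beta$ vanishes on $W$. Logarithmic forms inject into cohomology \cite{De}, and $H^2(X)\to H^2(W)$ is injective. Hence $g^*\beta=0$, so $g$ has rank one and maps into $C$. Since $\pi_1(W)=\pi_1(X)$, we have $\rho=\rho_0\circ g_*$.
\end{proof}

\section{Harmonic Maps into $\Tb$}

\begin{theorem}[cf.\ Sun \cite{Sun}]\label{avoid}
Let $\Omega$ be a Riemannian manifold of dimension $m\ge2$ and let $u:\Omega\to\Tb$ be harmonic. If no function $\ell_\alpha\circ u$ vanishes identically, then $u(\Omega)\subset\T$.
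\end{theorem}

Suppose instead that $u(x_0)$ lies in the stratum of a nonempty multicurve $\sigma$. For $\alpha\in\sigma$ put $f_\alpha=\ell_\alpha^{1/2}\circ u$. Cubes are closed cubes in normal coordinates at $x_0$, and $|Q|$ is Lebesgue measure. The next lemma is proved in Appendix~I.

\begin{lemma}\label{doubling}
There are a cube $Q_0$ centered at $x_0$ and a constant $A\ge1$ such that
\[
0<\sup_Qf_\alpha^2\le A\,\avg_{Q'}f_\alpha^2
\]
for all $\alpha\in\sigma$ and all cubes $Q'\subset Q\subset Q_0$ such that the side of $Q'$ is at least half that of $Q$.
\end{lemma}

Put $\kappa=1/(2A)$. For such cubes and $f=f_\alpha$, the lemma gives
\begin{equation}\label{kappa}
\sup_{Q'}f\ge\kappa\sup_Qf,\qquad
\Big|\{x\in Q:f(x)\ge\kappa\sup_Qf\}\Big|\ge\kappa|Q|.
\end{equation}

\begin{lemma}\label{small}
For $Q\subset Q_0$ and $i\ge0$, the set $\{x\in Q:f(x)<\kappa^{2i}\sup_Qf\}$ has measure at most $(1-\kappa)^i|Q|$.
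\end{lemma}

\begin{proof}
Let $0<t\le\sup_Qf$. The set $\{f<t\}\cap Q$ is the union of the maximal dyadic subcubes on which $\sup f<t$. The parent of such a cube has $\sup f\ge t$. By \eqref{kappa}, $f\ge\kappa^2t$ on a fraction at least $\kappa$ of the cube. Therefore $|\{f<\kappa^2t\}\cap Q|\le(1-\kappa)|\{f<t\}\cap Q|$. Now iterate.
\end{proof}

\begin{proof}[Proof of Theorem \ref{avoid}]
Near $u(x_0)$, curves outside $\sigma$ have length bounded below. We may therefore shrink $Q_0$ so that $s\circ u=\min_{\alpha\in\sigma}f_\alpha$ on it. Put $Q_j=2^{-j}Q_0$. We fix constants in the following order.
\begin{itemize}
\item Choose $C_0$ so that $\sup_{Q_{j+1}}w\le C_0\avg_{Q_j}w$ for all $j$ and all subharmonic $w\ge0$.
\item By \eqref{kappa}, $\sup_{Q_j}f_\alpha\ge\kappa^j\sup_{Q_0}f_\alpha$. By Lemma~\ref{small} we can choose $\delta>0$ so that for all $j$ the set
\[
B_j=\{x\in Q_j:s(u(x))<\delta\kappa^j\}
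\]
has measure at most $\kappa|Q_j|/(2C_0)$.
\item Put $\varepsilon=\delta/(2\operatorname{Lip}s)$ and $\varepsilon_j=\varepsilon(\kappa/2)^j$.
\item Since $u(Q_0)$ is compact and $\T$ is dense, we can choose $c_0$ with $d(u,K_{c_0})\le\varepsilon$ on $Q_0$. Put $c_{j+1}=c_j\exp(2^{1-j}C_1\varepsilon/\delta)$.
\end{itemize}
We claim that for every $j$,
\begin{equation}\label{induct}
d(u,K_{c_j})\le\varepsilon_j\quad\text{on }Q_j.
\end{equation}
This holds for $j=0$. Assume it for $j$, and let $x\in Q_j\setminus B_j$. The geodesic from $u(x)$ to the nearest point of $K_{c_j}$ has length at most $\varepsilon_j$, so $s\ge\delta\kappa^j/2$ along it. By (W4), $\log L$ changes along it by at most $2C_1\varepsilon_j/(\delta\kappa^j)=2^{1-j}C_1\varepsilon/\delta$. Hence $u(x)\in K_{c_{j+1}}$.

The subharmonic function $w=d(u,K_{c_{j+1}})$ thus vanishes on $Q_j\setminus B_j$, and it is at most $\varepsilon_j$ on $Q_j$. Therefore
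\[
\sup_{Q_{j+1}}w\le C_0\,\varepsilon_j\,\frac{|B_j|}{|Q_j|}\le\varepsilon_{j+1},
\]
which proves \eqref{induct}. The numbers $c_j$ increase to a finite limit $c$, and \eqref{induct} gives $d(u(x_0),K_c)=0$. But $K_c$ is a compact subset of $\T$, a contradiction.
\end{proof}

\section{Sufficiently Large Homomorphisms}

\begin{theorem}\label{dich}
Let $X$ be compact K\"ahler or smooth quasi-projective, and let $\rho:\pi_1(X)\to\Mod(S)[3]$ have sufficiently large image. Then either $\rho$ is induced by a holomorphic or antiholomorphic map $X\to\M$, or $\rho$ virtually factors through a curve.
\end{theorem}

The second alternative is trivial for curves, so assume $d=\dim_\C X\ge2$. A pure class is either a multitwist, possibly trivial, or has a pseudo-Anosov component. We separate two cases accordingly.

\subsection{Case I: Every Meridian Maps to a Multitwist}
This case includes compact $X$, where $D=\emptyset$. Give $X$ a complete K\"ahler metric $\omega$ of finite volume which dominates a smooth metric on $\overline X$. For $D\neq\emptyset$, a metric of Poincar\'e type will do.

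\smallskip\noindent\emph{Step 1: a harmonic map into $\T$.}
Cover $\overline X$ by finitely many polydiscs $U_a$ in which $D$ is a union of coordinate hyperplanes. Let $\{\chi_a\}$ be a subordinate smooth partition of unity. The group $\rho(\pi_1(U_a\setminus D))$ is generated by commuting multitwists. It therefore fixes a point of $\Tb$, namely any point where all their curves are pinched. This gives an equivariant locally constant map $P_a$ from the preimage of $U_a\setminus D$ in $\widetilde X$ to $\Tb$.

The function $d(P_a,P_b)$ descends to a locally constant function on $(U_a\cap U_b)\setminus D$. It extends across $D$, since $D$ does not separate locally. So it is bounded on $\operatorname{supp}\chi_a\cap\operatorname{supp}\chi_b$. Let $u_0(x)$ be the barycenter of $\sum_a\chi_a(x)\delta_{P_a(x)}$. Barycenters are $1$-Lipschitz for the Wasserstein distance \cite{St}. Hence $u_0$ is equivariant with bounded gradient, and has finite energy.

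By Section~\ref{npc} there is an equivariant harmonic map $u:\widetilde X\to\Tb$ of finite energy. The curves $\alpha$ with $\ell_\alpha\circ u\equiv0$ form an invariant multicurve, so there are none. By Theorem~\ref{avoid}, $u$ takes values in $\T$. It is therefore smooth, and it descends to $\bar u:X\to\M$.

\smallskip\noindent\emph{Step 2: the Bochner formula.}
Siu's formula \cite{Siu} writes the sum of $|\nabla^{0,1}\partial u|^2$ and a nonnegative curvature term as the divergence of a vector field bounded by $C|du|\,|\nabla^{0,1}\partial u|$. Integrate it against $\chi^2$, where $\chi$ is a cutoff function. The sum then has integral against $\chi^2$ at most $C\int|d\chi|^2|du|^2$. By completeness and finiteness of the energy, this bound can be made to tend to zero while $\chi\to1$. So both terms vanish. In particular $u$ is pluriharmonic, and hence real analytic.

Write the restriction of $du$ to $T^{1,0}\widetilde X$ as $a+b$, with $a$ of type $(1,0)$ and $b$ of type $(0,1)$. By (W5), the vanishing of the curvature term means that
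\[
a(V)\otimes b(V')=a(V')\otimes b(V)\quad\text{for all }V,V'.
\]
If $b\equiv0$ or $a\equiv0$, then $\bar u$ is holomorphic or antiholomorphic and we are done. Otherwise both are nonzero on a dense open set. There the identity shows that they have rank one and the same kernel. By continuity, $\ker du$ contains a complex hyperplane at every point, so the real rank of $u$ is at most two.

The rank equals two somewhere. Otherwise $u$ would map into a geodesic \cite[Theorem 3]{Sa}, and the image of $\rho$ would be virtually cyclic. In the quasi-projective case the same argument applies to the harmonic map $\bar u|_W$.

\smallskip\noindent\emph{Step 3: the fibers.}
By the Sard--Federer theorem \cite[3.4.3]{Fe}, the image of the set where the rank is at most one has $\mathcal H^2$-measure zero. Over any other point of $\bar u(X)$, the fiber is a closed complex hypersurface. The coarea formula gives
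\[
\int_{\bar u(X)}\mathcal H^{2d-2}\big(\bar u^{-1}(y)\big)\,d\mathcal H^2(y)\le\int_X|du|^2<\infty .
\]
So for almost every $y\in\bar u(X)$, the fiber is a complex hypersurface of finite volume. Note that $\rho$ is trivial on any connected subvariety of a fiber.

\emph{Suppose that $X$ is compact.} Let $F$ be a component of such a fiber. The rank is two near $F$, and the plane $d\bar u(T_xX)$ is constant along $F$. Compose $\bar u$ with a local projection to that plane. By Ehresmann's theorem, a neighborhood $U$ of $F$ is fibered over a disc by compact connected hypersurfaces $F_t$, on each of which $\bar u$ is constant.

An effective divisor homologous to $F$ has intersection number zero with $F_t\cdot\omega^{d-2}$. So if it meets $F_t$, it contains $F_t$, and comparing volumes shows that it equals $F_t$. Let $V$ be an irreducible component of the cycle space containing uncountably many $F_t$. It is compact \cite{Fu}. Its members cover $X$, and exactly one passes through each point of $U$. So $V$ is a curve, and its universal family is bimeromorphic to $X$. The resulting meromorphic map from $X$ to $V$ is holomorphic, because a point of indeterminacy would lie on every $F_t$. Normalize $V$ and apply Lemma~\ref{descent}.

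\emph{Suppose that $X$ is quasi-projective.} By Bishop's theorem \cite{Bi}, a fiber of finite volume has analytic closure in $\overline X$, so it is algebraic. The set $\bar u(W)$ has positive $\mathcal H^2$-measure. Hence $W$ contains uncountably many pairwise disjoint irreducible algebraic curves on which $\bar u$ is constant. Keep uncountably many whose closures have the same cohomology class, and let $k\ge0$ be its self-intersection.

If $k>0$, each of these closures meets a fixed one in one of its finitely many points at infinity. Uncountably many of them then pass through the same point with the same multiplicity. Keeping only these and blowing up that point lowers $k$ without changing $W$. After finitely many steps $k=0$, and the closures are disjoint. Theorem~\ref{totaro} gives a fibration with three of them as fibers. The others are disjoint from these fibers, so they lie in fibers as well, and one of them is a general fiber. Lemmas~\ref{descent} and~\ref{extend} finish Case~I.

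\subsection{Case II: Some Meridian Has a Pseudo-Anosov Component}
Here $X$ is quasi-projective, and the meridian is also a meridian of $W$. The following lemma is proved in Appendix~II.

\begin{lemma}\label{meridian}
Let $W$ be a smooth quasi-projective surface and let $\rho:\pi_1(W)\to\Mod(S)[3]$ have sufficiently large image. If the image of some meridian has a pseudo-Anosov component, then $\rho$ virtually factors through a curve.
\end{lemma}

Together with Lemma~\ref{extend}, this completes the proof of Theorem~\ref{dich}. \qed

\section{Arbitrary Homomorphisms}

\subsection{Proof of Theorem \ref{factor}}\label{pffactor}
We pass to finite \'etale covers freely and keep the name $X$.

\smallskip\noindent\emph{Step 1: cutting the surface.}
Choose a multicurve $\sigma$, possibly empty, with the largest number of components among those preserved by a finite index subgroup of the image of $\rho$. Let $S_1,\dots,S_k$ be the complementary pieces, with the cuts regarded as marked points. Let $G_\sigma\subset\PMod(S)$ be the subgroup preserving each curve of $\sigma$ with its two sides. There is a central extension
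\begin{equation}\label{ext}
1\to\Z^\sigma\to G_\sigma\to\prod_j\PMod(S_j)\to1,
\end{equation}
with kernel generated by the twists about $\sigma$ \cite[Section 3.6]{FM}.

The group $G_\sigma$ is obtained from the product of the mapping class groups of the bordered pieces by identifying the two boundary twists at each $\alpha\in\sigma$. Hence the $\alpha$-component of the class of \eqref{ext} is, up to sign,
\begin{equation}\label{psi}
e_\alpha=\psi_{\alpha^+}+\psi_{\alpha^-}.
\end{equation}
Here $\alpha^\pm$ are the two marked points coming from $\alpha$, and $\psi_p$ is the first Chern class of the cotangent line at $p$.

After a finite cover, $\rho$ takes values in $G_\sigma$, and the induced homomorphisms $\rho_j$ take values in $\Mod(S_j)[3]$. By maximality of $\sigma$ and Section~\ref{mcg}, each $\rho_j$ has cyclic or sufficiently large image. The trivial group counts as cyclic.

\smallskip\noindent\emph{Step 2: the pieces.}
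Apply Theorem~\ref{dich} to each $\rho_j$ with sufficiently large image. After a further cover, $\rho_j$ factors through a holomorphic map $\Phi_j:X\to Y_j$. Here $Y_j$ is a hyperbolic curve, the moduli space $\M$ of $S_j$, or the complex conjugate of that moduli space. Each remaining $\rho_j$ factors through $H_1(X,\Z)/\text{torsion}=\pi_1(\Alb(X))$. Put
\[
B=\prod_jY_j,\qquad Y_0=B\times\Alb(X),
\]
and let $\Phi_0:X\to Y_0$ be the product of the $\Phi_j$ and the Albanese map. We obtain a homomorphism
\[
r:\pi_1(Y_0)\to\prod_j\PMod(S_j),\qquad r\circ\Phi_{0*}=(\rho_j)_j .
\]
The universal cover of $Y_0$ is a product of Teichm\"uller spaces, discs and a vector space. It is contractible and Stein. In the quasi-projective case $\Phi_0$ is algebraic.

\smallskip\noindent\emph{Step 3: the twists.}
We claim that $r^*e_\alpha=c_1(L_\alpha)$ for an algebraic line bundle $L_\alpha$ pulled back from $B$. By \eqref{psi}, it suffices to treat a class $\psi_p$ on a single piece.
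\begin{itemize}
\item If $Y_j$ is a moduli space or its conjugate, use the cotangent line bundle or the dual of its conjugate.
\item If $Y_j$ is a curve, every class in $H^2(Y_j,\Z)$ is algebraic.
\item If $\rho_j$ has cyclic image, the pulled back class is zero, since $H^2(\Z,\Z)=0$.
\end{itemize}

The homomorphism $\rho$ lifts $(\rho_j)_j$ to the extension \eqref{ext}. Therefore $c_1(\Phi_0^*L_\alpha)=0$ in $H^2(X,\Z)$. It follows that $\Phi_0^*L_\alpha$ is the pullback of a topologically trivial line bundle $N_\alpha$ on $\Alb(X)$. For compact $X$, this is the equality $\Pic^0(X)=\Pic^0(\Alb(X))$.

For quasi-projective $X$, extend $\Phi_0^*L_\alpha$ to $\overline X$. The first Chern class of the extension vanishes on $X$, so it is an integral combination of the components of $D$. After a twist by that combination, the extension lies in $\Pic^0(\overline X)=\Pic^0(\Alb(\overline X))$. Pulling back to $\Alb(X)$ gives $N_\alpha$, and in this case the isomorphism is algebraic.

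Let $Y\to Y_0$ be the principal $(\C^*)^\sigma$-bundle associated with the line bundles $L_\alpha\otimes N_\alpha^{-1}$. These are trivial on $X$, so $\Phi_0$ lifts to a holomorphic map $\Phi:X\to Y$. In the quasi-projective case, $Y$ is quasi-projective and $\Phi$ is algebraic. The bundle is holomorphically trivial over the contractible Stein manifold $\widetilde Y_0$. Hence $\widetilde Y\cong\widetilde Y_0\times\C^\sigma$ is contractible and Stein.

The group $\pi_1(Y)$ is the central extension of $\pi_1(Y_0)$ by $\Z^\sigma$ with class $(r^*e_\alpha)_\alpha$. So $r$ lifts to a homomorphism $R:\pi_1(Y)\to G_\sigma$. The homomorphisms $\rho$ and $R\circ\Phi_*$ both lift $(\rho_j)_j$. They therefore differ by a homomorphism $\pi_1(X)\to\Z^\sigma$. This factors through $\pi_1(\Alb(X))$, so it has the form $\chi\circ\Phi_*$ with $\chi:\pi_1(Y)\to\Z^\sigma$. As $\Z^\sigma$ is central, $\hat\rho=\chi\cdot R$ is a homomorphism, and $\rho=\hat\rho\circ\Phi_*$. \qed

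\subsection{Proof of Theorem \ref{main}}
Take $\Phi:X'\to Y$ as in Theorem~\ref{factor}, with $X'\to X$ Galois. The map $\Phi$ is proper. This is clear for compact $X$. In the quasi-projective case, failure of properness would give a punctured disc in $X'$, tending to infinity, over whose center $\Phi$ extends. The loop around the center would be trivial in $\pi_1(Y)$, and so lie in $\ker\rho$. This is excluded by hypothesis.

Replace $\Phi$ by the product of its translates under the deck group. Then $N=\ker\Phi_*$ is normal in $\pi_1(X)$ and contained in $\ker\rho$. The manifold $\widetilde X/N$ is a component of $X'\times_Y\widetilde Y$, so it is proper over the Stein manifold $\widetilde Y$. Hence it is holomorphically convex.

Suppose now that the image is sufficiently large. By Theorem~\ref{dich}, the restriction $\rho'$ of $\rho$ to a finite cover $X'$ factors through a holomorphic map to $\M$, to its conjugate, or to a curve $C$. This map is proper by the argument above. Thus $\widetilde X/\ker\rho'$ is proper over $\T$, over its conjugate, or over the cover of $C$ defined by $\ker\rho_0$. The last is a noncompact Riemann surface, so all three are Stein. Therefore $\widetilde X/\ker\rho'$ is holomorphically convex, and so is its finite quotient $\widetilde X/\ker\rho$.

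The last assertion of the theorem follows by applying the first to a finite cover. \qed

\subsection{Proofs of the Corollaries}

\begin{proof}[Proof of Corollary \ref{mixed}]
Pass to a finite cover. By \cite[Theorem 1]{EKPR}, the kernel of any complex linear representation contains a normal subgroup $N_0$ with $\widetilde X/N_0$ holomorphically convex. Theorem~\ref{main} gives such a subgroup $N_i$ for each factor $\Mod(S_i)$. The intersection of all the $N_i$ is trivial. So $\widetilde X$ is a component of the fiber product of the covers $\widetilde X/N_i$ over $X$. It is therefore a closed submanifold of their product, and is holomorphically convex.

For the second assertion, let $\Pi$ be a closed hyperbolic surface group which is normal in a group $E$. Since $\Pi$ has trivial center, $E$ embeds in $(E/\Pi)\times\operatorname{Aut}(\Pi)$. The group $\operatorname{Aut}(\Pi)$ contains the mapping class group of the once-marked surface with index two \cite{FM}. Now use induction.
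\end{proof}

\begin{proof}[Proof of Corollary \ref{morphism}]
Use the notation of Section~\ref{pffactor}, on a Galois cover $X'$. The bundles $N_\alpha^{-1}$ define a semi-abelian extension $G$ of $\Alb(X')$ by $(\C^*)^\sigma$, and $Y\to B$ is a principal $G$-bundle. Let $G_0\subset G$ be the largest connected algebraic subgroup with $\hat\rho(\pi_1(G_0))$ finite. It exists because the sum of two such subgroups is another. Let $\Psi:X'\to Y/G_0$ be the induced map.

If $\Psi$ contracts a connected subvariety $Z$, then $\Phi(Z)$ lies in a $G_0$-orbit, so $\rho(\pi_1(Z))$ is finite. Conversely, suppose that $\rho(\pi_1(Z))$ is finite, and let $Z_1$ be a resolution of a component of $Z$. Each $\Phi_j$ is constant on $Z_1$. For a moduli space, this holds because $Z_1$ is compact and lifts to $\T$. For a curve, a nonconstant map would send $\pi_1(Z_1)$ onto a subgroup of finite index, on which $\rho_j$ has infinite image.

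So $\Phi(Z_1)$ lies in one fiber of $Y\to B$. Its differences generate a connected algebraic subgroup of $G$, in whose fundamental group the image of $\pi_1(Z_1)$ has finite index. This subgroup lies in $G_0$, and hence $\Psi$ contracts $Z$.

The Stein factorization of $\Psi$ is thus a Shafarevich morphism for $X'$. The condition on $Z$ is invariant under the deck group, so that group acts on the factorization. The quotient is the required map for $X$.
\end{proof}

\section{Appendix I: The Doubling Estimate}

We prove Lemma~\ref{doubling}. Fix $\alpha$, a point $x_0$ with $\ell_\alpha(u(x_0))=0$, and a small geodesic ball $B$ about $x_0$ on whose closure $\ell_\alpha\circ u\le1/2$.

\subsection{Smooth Approximation}
Fix $P\in\T$. For $0<t<1$, let $u_t(x)$ be the point at fraction $t$ of the geodesic from $u(x)$ to $P$. The energy of $u_t$ is at most that of $u$. By (W1), $u_t(\overline B)$ is a compact subset of $\T$, so it lies in some $K_c$.

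Let $v_t$ solve the Dirichlet problem on $B$ with the boundary values of $u_t$. Projection to $K_c$ does not increase energy. By uniqueness, $v_t$ takes values in $K_c$, so it is a smooth harmonic map to $\T$. By the maximum principle, $v_t\to u$ uniformly as $t\to0$. For small $t$ we have $\ell_\alpha\circ v_t\le1$, and $|dv_t|$ is bounded on $\frac12B$ independently of $t$. Below, $C$ and the implied constants do not depend on $t$.

\subsection{The Frequency Function}
Write $v=v_t$ and put
\[
f=\ell_\alpha^{1/2}\circ v>0,\qquad\theta=\langle J\lambda_\alpha,dv\rangle,\qquad e=|df|^2+|\theta|^2 .
\]
Since $J$ is parallel and $v$ is harmonic, (W3) gives
\begin{gather*}
\Delta f=\frac{3|\theta|^2}{f}+O(f^3),\qquad
\dv\theta=-\frac{3\langle\theta,df\rangle}{f}+O(f^3),\\
d\theta=\frac{3\,df\wedge\theta}{f}+O(f^3).
\end{gather*}
Let $\Theta=df\otimes df+\theta\otimes\theta-\frac12eg$, where $g$ is the metric of the domain. Then
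\[
(\dv\Theta)_j=(\Delta f)f_j+(\dv\theta)\theta_j+\theta^i(d\theta)_{ij}.
\]
The terms containing $1/f$ cancel, so $|\dv\Theta|\le Cf\sqrt e$.

Fix a small $r_1$. For $x\in\frac14B$ and $r\le r_1$, put
\[
I=\int_{\partial B_r(x)}f^2,\qquad E=\int_{B_r(x)}e,\qquad F=\int_{\partial B_r(x)}f\,\partial_rf .
\]
By (W2), $f^2$ is subharmonic, so $F\ge0$. Also
\begin{equation}\label{Iprime}
I'=\Big(\frac{m-1}{r}+O(r)\Big)I+2F .
\end{equation}
Thus $I$ is nondecreasing and $\int_{B_r}f^2\le rI$. Since $F=\int_{B_r}(|df|^2+f\Delta f)$, we get
\begin{equation}\label{Fbounds}
E-CrI\le F\le3E+CrI .
\end{equation}
Apply the divergence theorem to $\Theta(r\partial_r,\cdot)$. Together with the Cauchy--Schwarz inequality, it gives
\begin{align}
E'&\ge\frac{m-2}{r}E+2\int_{\partial B_r}(\partial_rf)^2-CE-C\int_{B_r}f^2\notag\\
&\ge\Big(\frac{m-2}{r}-C\Big)E+\frac{2F^2}{I}-CrI.\label{Eprime}
\end{align}
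Put $\nu=rE/I$. From \eqref{Iprime} and \eqref{Eprime},
\[
\nu'\ge-C\nu-Cr^2+\frac{2F}{I}\cdot\frac{r(F-E)}{I}.
\]
By \eqref{Fbounds}, $r(F-E)/I\ge-Cr^2$ and $0\le F/I\le3\nu/r+Cr$. Hence $\nu'\ge-C(\nu+1)$, and so $\nu(r)\le C(\nu(r_1)+1)$. Now \eqref{Iprime} and \eqref{Fbounds} give
\begin{equation}\label{growth}
I(r)\ge(r/r')^{b}\,I(r')\quad\text{for }r\le r'\le r_1,\qquad b=C\Big(1+\frac1{I(r_1)}\Big).
\end{equation}

\subsection{Proof of Lemma \ref{doubling}}
Let $t\to0$, and define $f$ and $I(x,r)$ using $u$. Then $f^2$ is subharmonic, $I(x,r)$ is nondecreasing in $r$, and \eqref{growth} holds whenever $I(x,r_1)>0$.

We first show that the zero set of $\ell_\alpha\circ u$ has empty interior. Otherwise, since the function is not identically zero, we can apply the above at a boundary point $x_0$ of the interior. Take $x$ in the interior with $d(x,x_0)<r_1$. Then $I(x,r)=0$ for small $r$, so $I(x,r_1)=0$ by \eqref{growth}. Hence $f=0$ on $B_{r_1}(x)$, which contains $x_0$. This is a contradiction.

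It follows that $I(x,r_1)$ is positive, and so bounded below for $x$ near $x_0$. Thus \eqref{growth} holds there with a fixed exponent. For $0<a<1$ and small $r$, the mean value inequality and monotonicity give
\[
\sup_{B_r(x)}f^2\le Cr^{1-m}I(x,2r)\le C_ar^{1-m}I(x,ar/2)\le C_a'\avg_{B_{ar}(x)}f^2 .
\]
Let $x$ be the center of $Q'$. Choose $r$ comparable to the side of $Q$, and $a$ depending only on $m$, so that $B_{ar}(x)\subset Q'\subset Q\subset B_r(x)$. The lemma follows. \qed

\section{Appendix II: Meridians with a Pseudo-Anosov Component}

We prove Lemma~\ref{meridian}. For $h\in\Mod(S)[3]$, let $\LL(h)\subset\mathcal{PML}$ be the finite set of attracting and repelling laminations of its pseudo-Anosov components. For $\lambda\in\LL(h)$, let $H_\lambda$ be the stabilizer of $\lambda$ in $\Mod(S)[3]$. We need three facts.
\begin{itemize}
\item[(a)] Every element of $\Mod(S)[3]$ commuting with $h$ lies in $H_\lambda$.
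\item[(b)] There is a homomorphism $\tau:H_\lambda\to\Z$ such that $\tau(h')\ne0$ if and only if $\lambda\in\LL(h')$.
\item[(c)] The subgroup $H_\lambda$ is an intersection of finite index subgroups.
\end{itemize}
Let $\Sigma$ be the subsurface filled by $\lambda$. An element commuting with $h$ preserves its canonical reduction system. By purity it preserves $\Sigma$ and commutes with $h|_\Sigma$, which gives (a). The restriction of $H_\lambda$ to $\Sigma$, with the boundary collapsed to marked points, is torsion-free and virtually cyclic. So it is infinite cyclic, which gives (b). A central extension of a cyclic group is abelian. Hence $H_\lambda$ commutes with a class in $\Mod(S)[3]$ that is supported on $\Sigma$ and has $\lambda$ as one of its laminations. By (a), $H_\lambda$ is the centralizer of that class. Since $\Mod(S)$ is residually finite \cite{FM}, (c) follows.

\smallskip\noindent\emph{Step 1: separating laminations.}
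Write $W=\overline W\setminus D$, with components $D_i$ and meridians $\gamma_i$. At a point of $D$, the local fundamental group is generated by one meridian or by two commuting ones. By (a) and (b), all laminations of its elements belong to the finite set formed by the laminations of these meridians. Up to conjugation, there are finitely many such sets.

By (c), there is a finite index normal subgroup of $\Mod(S)[3]$ under which distinct members of each set lie in distinct orbits. Replace $W$ by the corresponding finite cover, with a normal crossing compactification mapping to $\overline W$. The new local groups lie in conjugates of the old ones. Put $\Gamma=\rho(\pi_1(W))$. We have arranged that each local group has at most one lamination in each $\Gamma$-orbit. Some meridian still has a lamination $\lambda$.

\smallskip\noindent\emph{Step 2: a nef divisor.}
Call $D_i$ \emph{active} if $\LL(\rho(\gamma_i))$ meets the orbit $\Gamma\lambda$. Let $Z$ be a connected component of the union of the active curves. Let $U$ be a regular neighborhood of $Z$, formed from tubular neighborhoods $U_i$ of its curves. Put $U^*=U\cap W$ and $U_i^*=U_i\cap W$.

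The meridian $\gamma_i$ is central in $\pi_1(U_i^*)$. So each component of the preimage of $U_i^*$ in $\widetilde W$ determines a conjugate of $\gamma_i$, and hence a unique lamination in $\Gamma\lambda$. By Step 1, these laminations agree over the crossings of $Z$. They define an equivariant locally constant function on the preimage of $U^*$. After conjugating, we conclude that $\rho(\pi_1(U^*))\subset H_\lambda$, and that $\lambda\in\LL(\rho(\gamma_i))$ for every $D_i\subset Z$.

Put $t_i=\tau(\rho(\gamma_i))\neq0$ for $D_i\subset Z$. Any other component of $D$ meeting $Z$ is inactive, so $\tau\circ\rho$ vanishes on its meridians in $U^*$. In $H_1(U_i^*,\Z)$, the class $(D_i^2)\gamma_i$ plus the sum of the meridians of the branches crossing $D_i$ is zero \cite{Mu}. Applying $\tau\circ\rho$ gives
\[
\Big(\sum_{D_j\subset Z}t_jD_j\Big)\cdot D_i=0\quad\text{for all }D_i\subset Z .
\]
By the triangle inequality, the divisor $Z^+=\sum|t_j|D_j$ satisfies $Z^+\cdot D_i\ge0$. So $Z^+$ is nef.

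\smallskip\noindent\emph{Step 3: the fibration.}
By Lemma~\ref{normal}, $H_\lambda\cap\Gamma$ has infinite index in $\Gamma$. By (c), it has index at least three in some finite quotient of $\Gamma$. In the corresponding Galois cover $W'$, the preimage of $U^*$ has at least three components. Choose a smooth compactification $\overline W{}'$ mapping to $\overline W$. Removing a divisor does not disconnect a manifold, so the preimage of $U$ also has at least three components. Each maps onto $U$ by properness. Therefore the pullback of $Z^+$ has at least three connected components, and each of them is nef.

By the Hodge index theorem, disjoint nonzero effective nef divisors have proportional classes. Theorem~\ref{totaro} gives a fibration of $\overline W{}'$ in which these components are multiples of fibers. Nearby fibers lie over $U$. So if $F$ is the intersection of a general fiber with $W'$, the group $\rho(\pi_1(F))$ fixes a lamination. It is also normal in the sufficiently large group $\rho(\pi_1(W'))$. By Lemma~\ref{normal} it is trivial, and Lemma~\ref{descent} completes the proof. \qed

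\begin{thebibliography}{99}\small

\bibitem{BBT} B. Bakker, Y. Brunebarbe and J. Tsimerman, \emph{The linear Shafarevich conjecture for quasiprojective varieties and algebraicity of Shafarevich morphisms}, preprint, 2024.

\bibitem{Bi} E. Bishop, \emph{Conditions for the analyticity of certain sets}, Michigan Math. J. 11 (1964).

\bibitem{BW} M. Bridgeman and Y. Wu, \emph{Uniform bounds on harmonic Beltrami differentials and Weil--Petersson curvatures}, J. Reine Angew. Math. 770 (2021).

\bibitem{CCE} F. Campana, B. Claudon and P. Eyssidieux, \emph{Repr\'esentations lin\'eaires des groupes k\"ahl\'eriens: factorisations et conjecture de Shafarevich lin\'eaire}, Compos. Math. 151 (2015).

\bibitem{CT} J. Carlson and D. Toledo, \emph{Harmonic mappings of K\"ahler manifolds to locally symmetric spaces}, Publ. Math. IH\'ES 69 (1989).

\bibitem{CS} K. Corlette and C. Simpson, \emph{On the classification of rank-two representations of quasiprojective fundamental groups}, Compos. Math. 144 (2008).

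\bibitem{DM1} G. Daskalopoulos and C. Mese, \emph{Rigidity of Teichm\"uller space}, Invent. Math. 224 (2021).

\bibitem{DM2} G. Daskalopoulos and C. Mese, \emph{Infinite energy maps and rigidity}, arXiv:2112.13961.

\bibitem{DW} G. Daskalopoulos and R. Wentworth, \emph{Classification of Weil--Petersson isometries}, Amer. J. Math. 125 (2003).

\bibitem{De} P. Deligne, \emph{Th\'eorie de Hodge II}, Publ. Math. IH\'ES 40 (1971).

\bibitem{Deng} Y. Deng, \emph{Topology, hyperbolicity, and the Shafarevich conjecture for complex algebraic varieties}, arXiv:2512.24458.

\bibitem{Ey} P. Eyssidieux, \emph{Sur la convexit\'e holomorphe des rev\^etements lin\'eaires r\'eductifs d'une vari\'et\'e projective alg\'ebrique complexe}, Invent. Math. 156 (2004).

\bibitem{EKPR} P. Eyssidieux, L. Katzarkov, T. Pantev and M. Ramachandran, \emph{Linear Shafarevich conjecture}, Ann. of Math. 176 (2012).

\bibitem{FM} B. Farb and D. Margalit, \emph{A Primer on Mapping Class Groups}, Princeton Univ. Press, 2012.

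\bibitem{Fe} H. Federer, \emph{Geometric Measure Theory}, Springer, 1969.

\bibitem{Fu} A. Fujiki, \emph{Closedness of the Douady spaces of compact K\"ahler spaces}, Publ. RIMS 14 (1978).

\bibitem{GL} N. Garofalo and F.-H. Lin, \emph{Monotonicity properties of variational integrals, $A_p$ weights and unique continuation}, Indiana Univ. Math. J. 35 (1986).

\bibitem{GM} M. Goresky and R. MacPherson, \emph{Stratified Morse Theory}, Springer, 1988.

\bibitem{GS} M. Gromov and R. Schoen, \emph{Harmonic maps into singular spaces and $p$-adic superrigidity for lattices in groups of rank one}, Publ. Math. IH\'ES 76 (1992).

\bibitem{Im} Y. Imayoshi, \emph{Holomorphic families of Riemann surfaces and Teichm\"uller spaces}, in Ann. of Math. Stud. 97, 1981.

\bibitem{Iv} N. Ivanov, \emph{Subgroups of Teichm\"uller Modular Groups}, Amer. Math. Soc., 1992.

\bibitem{JK} A. Javanpeykar and R. Kucharczyk, \emph{Algebraicity of analytic maps to a hyperbolic variety}, Math. Nachr. 293 (2020).

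\bibitem{JY} J. Jost and S.-T. Yau, \emph{Harmonic mappings and K\"ahler manifolds}, Math. Ann. 262 (1983).

\bibitem{Ka} L. Katzarkov, \emph{Nilpotent groups and universal coverings of smooth projective varieties}, J. Differential Geom. 45 (1997).

\bibitem{KS1} N. Korevaar and R. Schoen, \emph{Sobolev spaces and harmonic maps for metric space targets}, Comm. Anal. Geom. 1 (1993).

\bibitem{KS2} N. Korevaar and R. Schoen, \emph{Global existence theorems for harmonic maps to non-locally compact spaces}, Comm. Anal. Geom. 5 (1997).

\bibitem{LPT} F. Loray, J. V. Pereira and F. Touzet, \emph{Representations of quasi-projective groups, flat connections and transversely projective foliations}, J. \'Ec. polytech. Math. 3 (2016).

\bibitem{MP} J. McCarthy and A. Papadopoulos, \emph{Dynamics on Thurston's sphere of projective measured foliations}, Comment. Math. Helv. 64 (1989).

\bibitem{Mu} D. Mumford, \emph{The topology of normal singularities of an algebraic surface and a criterion for simplicity}, Publ. Math. IH\'ES 9 (1961).

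\bibitem{O1} OpenAI, \emph{A surface counterexample to Shafarevich holomorphic convexity}, preprint, September 2026, github.com/openai/math.

\bibitem{O2} OpenAI, \emph{A projective fourfold with large fundamental group and non-Stein universal cover}, preprint, October 2026, github.com/openai/math.

\bibitem{Sa} J. H. Sampson, \emph{Some properties and applications of harmonic mappings}, Ann. Sci. \'Ecole Norm. Sup. 11 (1978).

\bibitem{Sch} G. Schumacher, \emph{Harmonic maps of the moduli space of compact Riemann surfaces}, Math. Ann. 275 (1986).

\bibitem{Siu} Y.-T. Siu, \emph{The complex-analyticity of harmonic maps and the strong rigidity of compact K\"ahler manifolds}, Ann. of Math. 112 (1980).

\bibitem{St} K.-T. Sturm, \emph{Probability measures on metric spaces of nonpositive curvature}, in Contemp. Math. 338, 2003.

\bibitem{Sun} Y. Sun, \emph{Regularity of harmonic maps into Teichm\"uller space}, arXiv preprint, September 2025.

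\bibitem{To} B. Totaro, \emph{The topology of smooth divisors and the arithmetic of abelian varieties}, Michigan Math. J. 48 (2000).

\bibitem{W1} S. Wolpert, \emph{Geodesic length functions and the Nielsen problem}, J. Differential Geom. 25 (1987).

\bibitem{W2} S. Wolpert, \emph{Geometry of the Weil--Petersson completion of Teichm\"uller space}, Surv. Differ. Geom. 8 (2003).

\bibitem{W3} S. Wolpert, \emph{Behavior of geodesic-length functions on Teichm\"uller space}, J. Differential Geom. 79 (2008).

\bibitem{W4} S. Wolpert, \emph{Extension of the Weil--Petersson connection}, Duke Math. J. 146 (2009).

\end{thebibliography}
\end{document}
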